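# The Tammes problem just beyond the cross-polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rankin determined the optimal spherical codes with at most $2n$ points in $\mathbb R^n$ in 1955. We solve the next case in all sufficiently large dimensions: the unique optimal code with $2n+1$ points consists of a pole and two dual simplices, as had been conjectured. We also show that the least possible maximal inner product of $2n+k$ unit vectors is $(1+o(1))\sqrt{k/2}\,/n$ when $k\to\infty$ and $k=o(\sqrt n)$. This answers a question of Balla and disproves his conjecture that the order is $k^{1/3}/n$. Both proofs start from a three-point bound, and neither uses a computer.

## 1. Introduction

An *$\alpha$-code* is a set of unit vectors in $\mathbb R^n$ whose pairwise inner products are at most $\alpha$. The Tammes problem asks for the least $\alpha=\rho(n,N)$ for which an $\alpha$-code with $N$ points exists.

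### Previous results

Rankin [R] determined $\rho(n,N)$ for $N\le 2n$. In particular $\rho(n,2n)=0$, and $\rho(n,N)>0$ for $N>2n$.

For $N=2n+1$ there is a conjectured answer. Let $\alpha_n$ be the solution in $(0,1)$ of
$$\alpha(1+b)=(1-\alpha)\sqrt{\frac{1+\alpha}{n(n-1)}},\qquad b=\sqrt{\alpha+\frac{1-\alpha}{n}}. \tag{1}$$
The solution is unique because the left side increases and the right side decreases with $\alpha$. Eliminating $b$ shows that $\alpha_n$ is a root of $n(n-2)^2x^3-n^2x^2-nx+1$. From (1),
$$b=\sqrt{2/n}+O(n^{-1}),\qquad \alpha_n=\frac1n-\frac{\sqrt2}{n^{3/2}}+O(n^{-2}). \tag{2}$$
Take a unit vector $y$ and unit vectors $\omega_1,\dots,\omega_n$ forming a regular simplex in $y^\perp$. Let $\mathcal C_n$ consist of $y$ and the points
$$A_i=\alpha_n y+\sqrt{1-\alpha_n^2}\,\omega_i,\qquad B_i=-by-\sqrt{1-b^2}\,\omega_i\qquad(1\le i\le n).$$
Then $y\cdot A_i=A_i\cdot B_j=B_i\cdot B_j=\alpha_n$ for $i\ne j$, and the other inner products are smaller.

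This code appears in Ericson and Zinoviev [EZ, Example 5.10.4]. Ballinger et al. [B+] conjectured that it is the unique optimal code of its size; see also the introduction of [CLL]. To my knowledge this was known only for $n=2$ and for $n=3$ (Schütte and van der Waerden [SW]).

For general $k$, Bukh and Cox [BC] used antipodal codes to show that $\rho(n,2n+k)=O(\sqrt k/n)$ when $n$ is large relative to $k$. They noted that linear programming gives a lower bound of about $k/n^2$. The best lower bound I know is due to Balla [Ba]:
$$\rho(n,2n+k)\ge\frac{(1+8k/27)^{1/3}-1}{2n+k}.$$
For $k=1$ this is about $0.045/n$. In his concluding remarks, Balla asked for the order of growth of $n\rho(n,2n+k)$ when $n$ is large relative to $k$. He conjectured that it is $k^{1/3}$.

### New results

**Theorem 1.** *There is an $n_0$ such that, for all $n\ge n_0$, we have $\rho(n,2n+1)=\alpha_n$ and every optimal code with $2n+1$ points is isometric to $\mathcal C_n$.*

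**Theorem 2.** *Let $n\to\infty$ and $1\le k=o(\sqrt n)$. Then*
$$\rho(n,2n+k)\ge(1-o(1))\frac{\sqrt{\lceil k/2\rceil}}{n},$$
*and $\rho(n,2n+k)=\Theta(\sqrt k/n)$. If also $k\to\infty$, then*
$$\rho(n,2n+k)=(1+o(1))\frac{\sqrt{k/2}}{n}.$$

It follows that the largest $\alpha$-code in $\mathbb R^n$ has
$$2n+(2+o(1))\,\alpha^2n^2$$
points whenever $\alpha n\to\infty$ and $\alpha=o(n^{-3/4})$. In this range Balla's theorem gives the upper bound $2n+O(\alpha^3n^3)$.

**Theorem 3.** $\rho(n,2n+2)=1/n-O(n^{-2})$.

I have not computed $n_0$, and Theorem 1 leaves the conjecture open in the finitely many dimensions $4\le n<n_0$.

### Method

We follow the strategy of Cohn and Woo [CW], which builds on Schrijver [S] and Bachoc and Vallentin [BV]. It combines positive semidefiniteness with a pointwise inequality on *triples* of points, and then reads off the structure of an extremal configuration by complementary slackness.

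In [CW] the three-point bound is sharp. Ours is not, but when $\alpha=O(1/n)$ its total slack is bounded independently of $n$. An approximate form of complementary slackness then shows that all but boundedly many points have a near-antipode (Sections 2 and 3). After that we count dimensions, using a positive-definite kernel on the resulting pairs (Section 4).

### Notation

We write $J$ for the all-ones matrix and $\mathbf 1$ for the all-ones vector. For a matrix $M$, the relation $M\ge0$ is entrywise, $M\succeq0$ means positive semidefinite, and $M_S$ is the principal submatrix on $S$. The operator norm is $\|M\|$, the Frobenius norm is $\|M\|_F$, and $\langle M,M'\rangle=\sum M_{xy}M'_{xy}$. For vectors, $|\xi|$ is the Euclidean norm and $|\xi|_1$ is the $\ell^1$ norm. Constants in $O(\cdot)$ are absolute.

Let $X\subset\mathbb R^n$ be an $\alpha$-code with $0<\alpha<1$ and $N=2n+k\ge 2n$ points. Put
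$$\beta=\frac{\alpha}{1-\alpha},\qquad L=1+\beta N,\qquad W_{xy}=\frac{\alpha-x\cdot y}{1-\alpha}\ \ (x\ne y),\qquad W_{xx}=0 .$$
Then $0\le W_{xy}\le1+2\beta$. The Gram matrix of $X$, divided by $1-\alpha$, is
$$G=I-W+\beta J\succeq0,\qquad \operatorname{rank}G\le n .$$
Since $W\ge 0$, the Perron–Frobenius theorem gives
$$\|W_S\|\le1+\beta|S|\qquad\text{for all }S\subseteq X. \tag{3}$$

## 2. A three-point bound

Let $\nu_1\ge\dots\ge\nu_N$ be the eigenvalues of $W$, with orthonormal eigenvectors $\phi_1,\dots,\phi_N$.

**Lemma 4.** *We have $1\le\nu_1\le L$ and $\nu_2=\dots=\nu_{N-n}=1$. Moreover,*
$$\sum_{i>N-n}(\nu_i+1)^2(2-\nu_i)+\sum_{x,y,z}W_{xy}W_{yz}W_{zx}+2k=(\nu_1-1)^2(\nu_1+2)\le L^3, \tag{4}$$
*and every term on the left is nonnegative.*

*Proof.* As quadratic forms, $W\succeq I$ on $\ker G$ and $W\preceq I$ on $\mathbf 1^\perp$. Hence $\nu_{N-n}\ge1\ge\nu_2$. Also $\nu_1\le L$ by (3). Now sum $(\nu+1)^2(2-\nu)=2+3\nu-\nu^3$ over all eigenvalues. Since $\operatorname{tr}W=0$, the sum equals $2N-\operatorname{tr}W^3$. Each of $\nu_2,\dots,\nu_{N-n}$ contributes $4$, and rearranging gives (4). ∎

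This is a three-point bound written in spectral form. Its pointwise inequality is $W_{xy}W_{yz}W_{zx}\ge0$. For its semidefinite part, write
$$(\nu+1)^2(2-\nu)=(\nu+1)^2+(\nu+1)^2(1-\nu).$$
Up to the rank-one matrix $\beta J$, the first summand corresponds to the two-point frame inequality. The second corresponds to
$$(1-\alpha)\operatorname{tr}G(G-2I)^2=\sum_x\Big|\sum_y(G-2I)_{xy}\,y\Big|^2\ge0,$$
which is positivity of a kernel invariant under the stabilizer of $x$, as in [BV, CW]. A similar use of the trace of a cube goes back to Rosenfeld [Ro].

We record two consequences. For a symmetric matrix $M$, put
$$\Phi(M)=\sum_{|\nu|>1}(|\nu|-1)^2(|\nu|+2),$$
where $\nu$ runs over the eigenvalues of $M$. By (4) and Cauchy interlacing,
$$\Phi(W_S)\le\Phi(W)\le2L^3\qquad\text{for all }S\subseteq X. \tag{5}$$

Lemma 4 also gives $\sum_{|\nu_i|\le2}(\nu_i^2-1)^2=O(L^3)$ and $\sum_{|\nu_i|>2}|\nu_i|^3=O(L^3)$. Suppose that $T$ is a real matrix with $|T\phi_i|\le|\nu_i|+2$ for all $i$. We have
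$$\langle W^2-I,T\rangle=\sum_i(\nu_i^2-1)\,\phi_i^{\mathsf T}T\phi_i .$$
Apply Cauchy–Schwarz to the terms with $|\nu_i|\le2$, and bound each other term by $2|\nu_i|^3$. This yields
$$|\langle W^2-I,T\rangle|=O\big(L^{3/2}\|T\|_F+L^3\big). \tag{6}$$

## 3. Almost every point has a near-antipode

Call $x$ and $y$ *partners* if $W_{xy}\ge4/5$. Assume $\beta\le1/25$. Then each point has at most one partner, since otherwise some three-point set $S$ would have $\|W_S\|\ge\frac45\sqrt2>1+3\beta$, contrary to (3).

If $x$ has a partner $x'$, call $x$ *paired* and put $m_x=W_{xx'}$. Otherwise call $x$ *single* and put $m_x=0$. Let $W^{\rm m}$ be the matrix that keeps the entries of $W$ between partners and is zero elsewhere.

**Proposition 5.** *There is an absolute constant $c_0>0$ such that $\beta L^3\le c_0$ implies*
$$\sum_{x\in X}|1-m_x|=O(L^3).$$

*Proof.* **Step 1: the rows of paired points.** Let $W'=W-W^{\rm m}$ and
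$$\mu=\sum_{x\text{ paired}}\ \sum_z (W'_{xz})^2 .$$
Define $T_{xz}=W'_{x'z}$ if $x$ is paired, and $T_{xz}=0$ if $x$ is single. Then $T\ge0$, its diagonal is zero, and $\|T\|_F^2=\mu$. Also $|T\phi_i|\le|W'\phi_i|\le|\nu_i|+2$.

For paired $x$ we have $(W^2)_{xz}\ge W_{xx'}W_{x'z}\ge\frac45T_{xz}$. So (6) gives
$$\tfrac45\mu\le\langle W^2-I,T\rangle=O(L^{3/2}\sqrt\mu+L^3),$$
and hence $\mu=O(L^3)$.

**Step 2: there are few singles.** Let $S$ be the set of singles and $s=|S|$. Applying (6) to the coordinate projection onto $S$ gives
$$\sum_{x\in S}(W^2)_{xx}=s+O(L^{3/2}\sqrt s+L^3). \tag{7}$$
The entries between $S$ and $X\setminus S$ contribute at most $\mu$ to the left side. Therefore
$$s-\operatorname{tr}(W_S)^2\le O(L^{3/2}\sqrt s+L^3). \tag{8}$$

We estimate $\|(W_S)^2-I\|_F^2$ in two ways. For $y\in S$ put $t_y=\sum_{x\in S}W_{xy}^2$. All entries of $W_S$ lie in $[0,4/5]$. With all indices running over $S$,
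$$\|(W_S)^2-I\|_F^2\ge\sum_y(t_y-1)^2+\sum_y\sum_{x\ne z}W_{xy}^2W_{yz}^2\ge\sum_y\Big((t_y-1)^2+t_y^2-\tfrac{16}{25}t_y\Big)\ge\frac s8 .$$
The last step holds because $2t^2-2.64\,t+1\ge0.1288$ for all real $t$.

For an upper bound, let $Z=\sum_{|\nu|>1}(\nu^2-1)^2$, summed over eigenvalues of $W_S$. By (3) and (5),
$$Z\le(2+\beta s)\,\Phi(W_S)\le2(2+\beta s)L^3 .$$
When $|\nu|\le1$ we have $(1-\nu^2)^2\le1-\nu^2$. Hence
$$\|(W_S)^2-I\|_F^2\le s-\operatorname{tr}(W_S)^2+\sum_{|\nu|>1}(\nu^2-1)+Z\le s-\operatorname{tr}(W_S)^2+\sqrt{sZ}+Z .$$
The two estimates and (8) give $s=O(L^3+Z)=O(L^3)+O(\beta L^3)\,s$. If $c_0$ is small enough, then $s=O(L^3)$.

**Step 3: conclusion.** By Lemma 4,
$$\operatorname{tr}W^2+N=\sum_i(\nu_i+1)^2\ge4(N-n)\ge2N,$$
so $\operatorname{tr}W^2\ge N$. By Steps 1 and 2 and (7), $\operatorname{tr}W^2=\sum_xm_x^2+O(L^3)$. Thus $\sum_x(1-m_x^2)\le O(L^3)$.

Since $m_x\le1+2\beta$, the negative terms of this sum have total absolute value at most $5\beta N\le5L$. Therefore $\sum|1-m_x|\le\sum|1-m_x^2|=O(L^3)$. ∎

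## 4. Counting dimensions

The following lemma extends the classical fact that vectors with nonpositive inner products keep this property after projection along one of them.

**Lemma 6.** *Let $Y,P\subseteq X$ be disjoint, with $\|W_Y\|<1$. Let $U$ be the $P\times Y$ block of $W$, and put*
$$R=(I-W_Y)^{-1},\qquad\tau=\mathbf 1^{\mathsf T}R\mathbf 1,\qquad\theta=\sqrt{\frac{\beta}{1+\beta\tau}},\qquad v=\theta(\mathbf 1+UR\mathbf 1).$$
*Then $R\ge0$ and $Y$ is linearly independent. The Gram matrix of the projections of $P$ onto $Y^\perp$, divided by $1-\alpha$, is*
$$\Gamma=I-W_P-URU^{\mathsf T}+vv^{\mathsf T}.$$

*Proof.* We have $R=\sum_{i\ge0}(W_Y)^i\ge0$. The matrix $G_Y=R^{-1}+\beta J$ is positive definite, with inverse $R-\theta^2RJR$. Put $g=UR\mathbf 1$. Using $\theta^2\beta\tau=\beta-\theta^2$, we find
$$(\beta J-U)\,G_Y^{-1}(\beta J-U)^{\mathsf T}=URU^{\mathsf T}+\beta J-\theta^2(\mathbf 1+g)(\mathbf 1+g)^{\mathsf T}.$$
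Subtracting this from $G_P=I-W_P+\beta J$ gives the Schur complement $\Gamma$. ∎

The next proof works with the kernel of a Gram matrix, an idea that Bukh and Cox [BC] used for antipodal codes. They had a two-sided bound on the inner products. We replace it by a positive semidefinite majorant.

**Proposition 7.** *Fix $0<\varepsilon\le1/5$ and $\gamma<1$. Consider a sequence of codes with $N\ge2n$ and $\beta L^3\to0$. Let $P=\{x:m_x\ge1-\varepsilon\}$, which is a union of $p$ pairs. Suppose that $Y\subseteq X\setminus P$ satisfies $\|W_Y\|\le\gamma$ and that $j:=p+|Y|-n\ge1$. Then*
$$\beta N\ge(2-2\varepsilon-o(1))\sqrt j .$$

*Proof.* Suppose not. Along a subsequence, $\beta N\le\kappa\sqrt j$ for a fixed $\kappa\in(0,2-2\varepsilon)$. Fix $\delta>0$ with $\kappa<2-2\varepsilon-\delta$.

For $x\in P$ put $\eta_x=\max(1-m_x,0)\le\varepsilon$. Proposition 5 gives $|X\setminus P|=O(L^3/\varepsilon)$ and $\sum\eta_x=O(L^3)$. So
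$$\beta|Y|\to0,\qquad\beta\sum_x\eta_x\to0 .$$

Apply Lemma 6 and write
$$\Gamma=I-W^{\rm m}_P-H+vv^{\mathsf T},\qquad H=W_P-W^{\rm m}_P+URU^{\mathsf T}\ge0 .$$
Call a vector $\xi\in\mathbb R^P$ *even* if $\xi_{x'}=\xi_x$ for all $x$, and *odd* if $\xi_{x'}=-\xi_x$ for all $x$. Let $u_x=(v_x+v_{x'})/2>0$ be the even part of $v$.

**Step 1: estimates for $u$.** For $\xi\ge0$ put $|\xi|_*=|\xi|+\sqrt\beta\,|\xi|_1$. Since $W\ge0$, we have $\xi^{\mathsf T}G\xi\le|\xi|_*^2$.

The vector $w=R\mathbf 1\ge0$ satisfies
$$\sqrt\beta\,|w|_*\le\frac{\sqrt{\beta|Y|}+\beta|Y|}{1-\gamma}\to0 .$$
For $\xi\ge0$ supported on $P$, Cauchy–Schwarz for $G$ gives
$$\xi^{\mathsf T}Uw=\beta|\xi|_1|w|_1-\xi^{\mathsf T}Gw\le2|\xi|_*|w|_* .$$
Since $\theta\le\sqrt\beta$, it follows that, uniformly over even $\xi\ge0$,
$$u\cdot\xi=v\cdot\xi\le(1+o(1))\sqrt\beta\,|\xi|_1+o(1)|\xi| .$$
First take $\xi=u$ and use $|u|_1\le\sqrt N|u|$. Then take $\xi_x=\eta_xu_x$ and use $|\xi|_1^2\le\sum\eta_x\sum\eta_xu_x^2$ and $|\xi|^2\le\sum\eta_xu_x^2$. We obtain
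$$|u|^2\le(\kappa+o(1))\sqrt j,\qquad\sum_x\eta_xu_x^2=o(1). \tag{9}$$

**Step 2: odd dependencies.** The odd vectors form a space of dimension $p$, and $\operatorname{rank}\Gamma\le n-|Y|$. So $\ker\Gamma$ contains a $j$-dimensional space of odd vectors. Let $Q$ be the orthogonal projection onto this space. Then $\operatorname{tr}Q=\|Q\|_F^2=j$ and $Q_{x'z}=-Q_{xz}$. From $\langle Q,\Gamma\rangle=0$ we get
$$\langle Q,H\rangle=\sum_x(1+m_x)Q_{xx}+v^{\mathsf T}Qv\ge\sum_x(2-\eta_x)Q_{xx}. \tag{10}$$

**Step 3: an even majorant.** Define
$$\ell_x=\min\Big(1,\frac{\eta_x}\delta\Big),\qquad\psi_x=\max\Big(\frac{u_x}{\sqrt\kappa},\sqrt{\ell_xQ_{xx}}\Big),\qquad\Psi_{xz}=\frac12\Big(\psi_x\psi_z+\frac{Q_{xz}^2}{\psi_x\psi_z}\Big).$$
Then $\Psi_{xz}\ge Q_{xz}$, and $\Psi\succeq0$ by the Schur product theorem. The rows and columns of $\Psi$ are even. From $H\ge0$ and $\langle\Psi,\Gamma\rangle\ge0$ we obtain
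$$\langle Q,H\rangle\le\langle\Psi,H\rangle\le\sum_x\eta_x\Psi_{xx}+u^{\mathsf T}\Psi u. \tag{11}$$

If $\eta_x>0$, then $\Psi_{xx}\le u_x^2/(2\kappa)+\frac12(\ell_x+\ell_x^{-1})Q_{xx}$ and $\frac12\eta_x(\ell_x+\ell_x^{-1})\le\eta_x+\delta$. So by (9),
$$\sum_x\eta_x\Psi_{xx}\le\sum_x(\eta_x+\delta)Q_{xx}+o(1).$$
Again by (9),
$$u\cdot\psi\le\frac{|u|^2}{\sqrt\kappa}+\Big(\frac1\delta\sum_x\eta_xu_x^2\Big)^{1/2}\sqrt j\le(\sqrt\kappa+o(1))\sqrt j .$$
Since $u_x/\psi_x\le\sqrt\kappa$, this gives
$$u^{\mathsf T}\Psi u\le\tfrac12(u\cdot\psi)^2+\tfrac12\kappa j\le(\kappa+o(1))j .$$

Now (10) and (11) give $\sum_x(2-2\eta_x-\delta)Q_{xx}\le(\kappa+o(1))j$. The left side is at least $(2-2\varepsilon-\delta)j$, which contradicts the choice of $\delta$. ∎

## 5. Proof of Theorem 2

**Lower bound.** Take an optimal code, with $\alpha=\rho(n,2n+k)>0$. We may assume $\alpha\le\sqrt{\lceil k/2\rceil}/n$. Then $L=O(\sqrt k)$ and $\beta L^3=O(k^2/n)\to0$.

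Fix $\varepsilon\in(0,1/5]$, define $P$ as in Proposition 7, and let $S=X\setminus P$. By Proposition 5, $\beta|S|\to0$. So $\|W_S\|<4/3$ for large $n$, by (3).

We split $S$ by the paving argument for nonnegative matrices [BHKW]. The vector $a=(\frac43I-W_S)^{-1}\mathbf 1$ is positive and satisfies $W_Sa\le\frac43a$. Choose a partition $S=Y\cup Y'$ that maximizes $\sum_{x\in Y,\,z\in Y'}a_xa_zW_{xz}$, labelled so that $|Y|\ge|S|/2$. Moving one point cannot increase this sum. Hence, for $x\in Y$,
$$\sum_{z\in Y}W_{xz}a_z\le\tfrac12(W_Sa)_x\le\tfrac23a_x .$$
It follows that $\|W_Y\|\le2/3$.

The integer $j=p+|Y|-n$ is at least $N/2-n=k/2$. Proposition 7 therefore gives
$$\beta N\ge(2-2\varepsilon-o(1))\sqrt{\lceil k/2\rceil}.$$
Since $\beta N=(2+o(1))\alpha n$ and $\varepsilon$ is arbitrary, the lower bound follows.

**Upper bound.** For fixed large $k$ this follows from [BC]. The following construction is uniform in $k$.

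Let $\mathsf H$ be a Hadamard matrix of order $h<n$ with $2h-2\ge k$. Let $m$ be the largest integer such that $n':=2mh-h+1\le n$. Then $m\ge1$ and $2mh\ge n-h$.

The matrix $K=(\mathsf H\otimes J_m)/(m\sqrt h)$ has $h$ singular values equal to $1$, and the rest are $0$. So
$$\begin{pmatrix}I&K\\K^{\mathsf T}&I\end{pmatrix}$$
is the Gram matrix of two orthonormal systems $e_1,\dots,e_{mh}$ and $f_1,\dots,f_{mh}$ that together span a space of dimension $2mh-h$. Let $z$ be a unit vector orthogonal to this space, and define $\alpha$ by $\alpha/(1-\alpha)=1/(2m\sqrt h)$. Consider the two families
$$\pm\sqrt{1-\alpha}\,e_i+\sqrt\alpha\,z,\qquad\pm\sqrt{1-\alpha}\,f_i-\sqrt\alpha\,z .$$
Inner products within a family are at most $\alpha$. Inner products between the families are at most $(1-\alpha)/(m\sqrt h)-\alpha=\alpha$.

This is an $\alpha$-code with $4mh=2n'+2h-2$ points in $\mathbb R^{n'}$. Adding $n-n'$ antipodal pairs in new orthogonal directions shows that
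$$\rho(n,2n+k)\le\frac{\sqrt h}{n-h}.$$
We can always take $h$ to be a power of $2$ with $h\le k+2$. If $k\to\infty$, we can take $h=(1+o(1))k/2$. This follows from the prime number theorem in arithmetic progressions and Paley's Hadamard matrices of order $q+1$ for primes $q\equiv3\pmod4$. ∎

## 6. Codes with $2n+1$ and $2n+2$ points

In this section $n$ is large, $k\in\{1,2\}$ and $0<\alpha\le1/n$. Then $\beta N\le2+o(1)$, and Proposition 5 gives $\sum_x|1-m_x|=O(1)$. So there are $O(1)$ singles and $p=n+O(1)$ pairs.

Write the pairs as $\{A_i,B_i\}$ and put $m_i=W_{A_iB_i}$. Write the $A\times B$ block of $W$ as $D+E$, where $D=\operatorname{diag}(m_i)$ and $E\ge0$ has zero diagonal. For a probability vector $c\in\mathbb R^p$, put
$$\bar A=\sum_ic_iA_i,\qquad\bar B=\sum_ic_iB_i,\qquad e=c^{\mathsf T}Ec,\qquad\Delta=\sum_i(c_i-1/p)^2 .$$
Then
$$\bar A\cdot\bar B=\alpha-(1-\alpha)\Big(\sum_im_ic_i^2+e\Big). \tag{12}$$
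With $d_i=c_i-1/p$ we have
$$\sum_im_ic_i^2=\frac1{p^2}\sum_im_i+\frac2p\sum_i(m_i-1)d_i+\sum_im_id_i^2 .$$
The three terms are $1/n+O(n^{-2})$, $O(\sqrt\Delta/n)$, and at least $\frac45\Delta$. Therefore
$$\sum_im_ic_i^2\ge\frac1n+\frac\Delta2-O(n^{-2}). \tag{13}$$

We choose $c$ as follows. If $V$ is a subspace with $p>n-\dim V$, then the vectors $A_i-B_i$ are linearly dependent modulo $V$. Exchange the names $A_i$ and $B_i$ wherever the coefficient is negative, and normalize. This gives a probability vector $c$ with
$$\bar A-\bar B\in V. \tag{14}$$

### 6.1 The number of singles

**Lemma 8.** *Let $n$ be large. If $k=2$, there are no singles. If $k=1$ and $\alpha=\alpha_n$, there is exactly one single.*

*Proof.* Suppose there are counterexamples with $n\to\infty$. Pass to a subsequence on which the set $S$ of singles has constant size $s$ and $W_S$ converges to a matrix $W^\infty$. This matrix has entries in $[0,4/5]$, and its norm is at most $1$ by (3).

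View $W^\infty$ as a weighted graph, and let $r$ be the number of its connected components with spectral radius $1$. Each such component has at least three vertices, so $r\le s/3$. Delete one vertex from each of them, and let $Y$ be the rest of $S$. By Perron–Frobenius, $\|W^\infty_Y\|<1$. So Proposition 7 applies with $\varepsilon=1/5$ and
$$j=\frac{k+s}2-r\ge\frac k2+\frac s6 .$$
Since $\frac85\sqrt2>2$, it gives $j=1$.

If $k=2$, then $s=0$. If $k=1$, then $s$ is odd, so either $s=1$, or $s=3$ and $r=1$. It remains to exclude the last case.

Let $S=\{y_1,y_2,y_3\}$, and let $(a_1,a_2,a_3)$ be a positive Perron vector of $W^\infty$. Then $\sum a_ly_l\to0$. There are $n-1$ pairs, so we can apply (14) with $V=\operatorname{span}(y_1,y_2)$. Write $\bar A=\bar A_V+q$ and $\bar B=\bar B_V+q$, where $\bar A_V,\bar B_V\in V$ and $q\perp V$.

The three numbers $\bar A\cdot y_l$ are at most $\alpha$, and $\sum a_l\,\bar A\cdot y_l=o(1)|\bar A|$. So each has absolute value at most $C\alpha+o(1)|\bar A|$, where $C$ denotes constants independent of $n$. Since $|y_1\cdot y_2|\le4/5$, it follows that
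$$|\bar A_V|\le C\alpha+o(1)|q| .$$
The same bound holds for $\bar B_V$. Hence $\bar A\cdot\bar B\ge|q|^2-|\bar A_V||\bar B_V|\ge-C\alpha^2$. Now (12) and (13) give $\alpha\ge1/n-Cn^{-2}$, which contradicts (2). ∎

**Proof of Theorem 3.** A regular simplex together with its negative shows that $\alpha:=\rho(n,2n+2)\le1/n$. By Lemma 8, an optimal code consists of $n+1$ pairs when $n$ is large. Apply (14) with $V=0$. Then $\bar A\cdot\bar B=|\bar A|^2\ge0$, and (12) and (13) give $\alpha\ge1/n-O(n^{-2})$. ∎

### 6.2 Proof of Theorem 1

Let $\alpha=\alpha_n$, let $b$ be as in (1), and let $X$ be any $\alpha$-code with $2n+1$ points. We show that $X$ is isometric to $\mathcal C_n$. This proves both optimality and uniqueness.

By Lemma 8, $X$ consists of one single $y$ and $n$ pairs. Apply (14) with $V=\mathbb Ry$, and write
$$\bar A=ay+q,\qquad\bar B=-hy+q,\qquad q\perp y .$$
Exchanging every $A_i$ with $B_i$ if necessary, assume $a+h\ge0$. Note that $a\le\alpha$.

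Let $F$ be the principal submatrix of $W$ on $B_1,\dots,B_n$, and put $f=c^{\mathsf T}Fc$. Computing $|\bar B|^2$ gives
$$h^2+|q|^2=b^2+(1-\alpha)(\Delta-f). \tag{15}$$

In $\mathcal C_n$ we have $E=F=0$, and all $m_i$ have a common value $m_*$. Applying (12) to $\mathcal C_n$ with uniform weights, and then using (1), gives
$$\frac{(1-\alpha)m_*}{n}=\alpha(1+b),\qquad m_*=\sqrt{\frac{n(1+\alpha)}{n-1}}=1+O(1/n). \tag{16}$$

**Step 1: the main inequality.** By (12) and (16),
$$(1-\alpha)\Big(\sum_im_ic_i^2-\frac{m_*}n+e\Big)+|q|^2=ah-\alpha b .$$
By (13), the left side is at least $-O(n^{-2})$. Since $\alpha b$ has order $n^{-3/2}$, we get $ah>0$. As $a+h\ge0$, both $a$ and $h$ are positive.

Put $\zeta=\alpha/(2b)$, which has order $n^{-1/2}$. By $(h-b)^2\ge0$ and (15),
$$\alpha(h-b)\le\zeta(h^2-b^2)\le\zeta(1-\alpha)(\Delta-f).$$
Since $ah-\alpha b=\alpha(h-b)-(\alpha-a)h$, we conclude that
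$$\sum_im_ic_i^2-\frac{m_*}n+e+\zeta f+|q|^2+(\alpha-a)h\le\zeta\Delta. \tag{17}$$
Together with (13), this gives
$$\Delta,\ e,\ |q|^2=O(n^{-2}),\qquad f=O(n^{-3/2}),\qquad\max_ic_i=O(1/n). \tag{18}$$

It remains to show that $X$ gains too little by making some $m_i$ smaller than $m_*$.

**Step 2: row sums.** Let $x\in X\setminus\{y\}$. Since $x\cdot y\le\alpha$, $0<h\le1$ and $0<a\le\alpha$, both $x\cdot\bar A$ and $x\cdot\bar B$ are at least $-\alpha-|q|=-O(1/n)$. On the other hand,
$$x\cdot\bar B\le\max_ic_i+\alpha-(1-\alpha)\sum_iW_{xB_i}c_i ,$$
and likewise for $\bar A$. Hence $\sum_i(W_{xA_i}+W_{xB_i})c_i=O(1/n)$.

At most $4n^2\Delta=O(1)$ indices have $c_i<1/(2n)$, and the entries of $W$ are bounded. So all row and column sums of $E$ and $F$ are $O(1)$. In particular $\|E\|$ and $\|F\|$ are $O(1)$.

Let $\sigma=\mathbf 1^{\mathsf T}(E+F)\mathbf 1$. Separating the rows and columns with $c_i<1/(2n)$ from the others gives
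$$\sigma=O\big(n^2(e+f+\Delta)\big)=O(\sqrt n). \tag{19}$$
The bound on row and column sums also gives
$$|E\mathbf 1|^2+|E^{\mathsf T}\mathbf 1|^2+|F\mathbf 1|^2=O(\sigma). \tag{20}$$

**Step 3: $\|F\|\le1/2$.** Suppose that $\lambda=\|F\|>1/2$, and let $\varphi\ge0$ be a unit Perron vector of $F$. Then $\lambda|\varphi|_1=\varphi\cdot F\mathbf 1=O(n^{1/4})$, so $\beta|\varphi|_1^2=o(1)$. The vectors $A_\varphi=\sum\varphi_iA_i$ and $B_\varphi=\sum\varphi_iB_i$ therefore satisfy
$$|A_\varphi|^2\le1+o(1),\qquad|B_\varphi|^2\le\tfrac12+o(1),\qquad A_\varphi\cdot B_\varphi\le-\tfrac45+o(1).$$
This contradicts Cauchy–Schwarz, because $16/25>1/2$.

**Step 4: a lower bound for the $m_i$.** Apply Lemma 6 with $Y=\{B_1,\dots,B_n\}$ and $P=\{A_1,\dots,A_n\}$. Here $U=D+E$, $R=(I-F)^{-1}$ and $\|R\|\le2$. The set $Y$ is a basis of $\mathbb R^n$, so $\Gamma=0$. That is,
$$W_P+URU^{\mathsf T}=I+vv^{\mathsf T}. \tag{21}$$

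Since $R\mathbf 1=\mathbf 1+RF\mathbf 1$, we have
$$\tau=n+\mathbf 1^{\mathsf T}F\mathbf 1+(F\mathbf 1)^{\mathsf T}R(F\mathbf 1)=n+O(\sigma)$$
and
$$v=\theta(\mathbf 1+D\mathbf 1+r),\qquad\text{where } r=E\mathbf 1+URF\mathbf 1\ge0 .$$
By (20), $|r|^2=O(\sigma)$. Also $\theta^2\le\beta=O(1/n)$.

Consider first the off-diagonal entries of (21). All matrices on the left are nonnegative, and $R\ge I+F$. So for $i\ne j$,
$$m_iF_{ij}m_j+E_{ij}m_j\le v_iv_j .$$
Thus $E_{ij}+F_{ij}\le2v_iv_j$. Using (20) once more,
$$\|E\|_F^2+\|F\|_F^2\le2v^{\mathsf T}(E+F)v\le2\theta^2(3\cdot\mathbf 1+r)^{\mathsf T}(E+F)(3\cdot\mathbf 1+r)=O(\sigma/n). \tag{22}$$

The diagonal entries of (21) read $m_i^2+\xi_i=1+v_i^2$, where $\xi_i=(URU^{\mathsf T}-D^2)_{ii}\ge0$. The matrices $E$ and $F$ have zero diagonal, and $R=I+RF=I+F+FRF$. So by (22),
$$\sum_i\xi_i=\operatorname{tr}(DFRFD)+2\operatorname{tr}(ERFD)+\operatorname{tr}(ERE^{\mathsf T})=O(\sigma/n).$$

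Put
$$\theta_*^2=\frac{\beta}{1+n\beta},\qquad g(m)=m^2-1-\theta_*^2(1+m)^2 .$$
The diagonal of (21) for the code $\mathcal C_n$ says that $g(m_*)=0$. For the code $X$ we have $v_i\ge\theta(1+m_i)$ and
$$\theta^2\ge\theta_*^2-\beta^2(\tau-n)=\theta_*^2-O(\sigma/n^2).$$
Hence $g(m_i)\ge-\xi_i-O(\sigma/n^2)$. For large $n$ we have $g'\ge1$ on $[4/5,2]$. It follows that
$$\sum_i\max(m_*-m_i,0)=O(\sigma/n). \tag{23}$$

**Step 5: conclusion.** By (18), (23) and (19),
$$\sum_im_ic_i^2\ge m_*\Big(\frac1n+\Delta\Big)-O\Big(\frac{\sigma}{n^3}\Big)\ge\frac{m_*}n+m_*\Delta-O\Big(\frac{e+f+\Delta}n\Big).$$
Substituting this into (17) gives
$$(m_*-\zeta)\Delta+e+\zeta f+|q|^2+(\alpha-a)h\le O(1/n)\,(\Delta+e+f).$$
Every term on the left is nonnegative. The coefficients of $\Delta$, $e$ and $f$ on the left have order at least $n^{-1/2}$. So for large $n$,
$$\Delta=e=f=0,\qquad q=0,\qquad a=\alpha .$$

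Thus $c$ is uniform and $E=F=0$. By (15), $h=b$. The diagonal of (21) now gives $g(m_i)=0$, so $m_i=m_*$ for every $i$.

The basis $B_1,\dots,B_n$ therefore has the same Gram matrix as in $\mathcal C_n$. Each $A_i$ has the same inner products with this basis as in $\mathcal C_n$, and $y=-\frac1{nb}\sum_iB_i$ in both codes. Hence $X$ is isometric to $\mathcal C_n$. ∎

Recall that a configuration is *universally optimal* if it minimizes energy for every completely monotonic function of squared distance [CW].

**Corollary 9.** *For large $n$, no configuration of $2n+1$ points in $S^{n-1}$ is universally optimal.*

*Proof.* Steep inverse power laws show that a universal optimum is an optimal code. By Theorem 1 it is $\mathcal C_n$. The potential $4-|x-z|^2$ shows that its points sum to zero. But the points of $\mathcal C_n$ sum to $(1+n\alpha_n-nb)y$, which is nonzero for large $n$ by (2). ∎

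## 7. What remains open

Theorem 1 does not cover small dimensions. For fixed $k\ge3$, Theorem 2 does not identify the exact constant. For example, when $k=3$ or $4$, it and [BC] place $n\rho(n,2n+k)$ asymptotically between $\sqrt2$ and $3/2$.

Some restriction on $k$ in Theorem 2 is necessary. As noted in [Ba], Sidel'nikov's codes give $\rho(n,2n+k)=O(n^{-2/3})$ for all $k\le n$ in infinitely many dimensions. So the square-root law cannot extend beyond $k$ of order $n^{2/3}$. The range between $n^{1/2}$ and $n^{2/3}$ is not decided here.

## References

[B+] B. Ballinger, G. Blekherman, H. Cohn, N. Giansiracusa, E. Kelly and A. Schürmann, *Experimental study of energy-minimizing point configurations on spheres*, Experiment. Math. 18 (2009), 257–283.

[Ba] I. Balla, *Small codes*, arXiv:2305.19047.

[BC] B. Bukh and C. Cox, *Nearly orthogonal vectors and small antipodal spherical codes*, Israel J. Math. 238 (2020), 359–388; arXiv:1803.02949.

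[BHKW] K. Berman, H. Halpern, V. Kaftal and G. Weiss, *Matrix norm inequalities and the relative Dixmier property*, Integral Equations Operator Theory 11 (1988), 28–48.

[BV] C. Bachoc and F. Vallentin, *New upper bounds for kissing numbers from semidefinite programming*, J. Amer. Math. Soc. 21 (2008), 909–924.

[CLL] H. Cohn, D. de Laat and N. Leijenhorst, *Optimality of spherical codes via exact semidefinite programming bounds*, arXiv:2403.16874.

[CW] H. Cohn and J. Woo, *Three-point bounds for energy minimization*, J. Amer. Math. Soc. 25 (2012), 929–958.

[EZ] T. Ericson and V. Zinoviev, *Codes on Euclidean Spheres*, North-Holland, 2001.

[R] R. A. Rankin, *The closest packing of spherical caps in $n$ dimensions*, Proc. Glasgow Math. Assoc. 2 (1955), 139–144.

[Ro] M. Rosenfeld, *Almost orthogonal lines in $E^d$*, in: Applied Geometry and Discrete Mathematics, DIMACS Series 4, Amer. Math. Soc., 1991, 489–492.

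[S] A. Schrijver, *New code upper bounds from the Terwilliger algebra and semidefinite programming*, IEEE Trans. Inform. Theory 51 (2005), 2859–2866.

[SW] K. Schütte and B. L. van der Waerden, *Auf welcher Kugel haben 5, 6, 7, 8 oder 9 Punkte mit Mindestabstand Eins Platz?*, Math. Ann. 123 (1951), 96–124.
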